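\documentclass[11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\WC}{\mathcal{W}}
\newcommand{\GC}{\mathcal{G}}
\newcommand{\RC}{\mathcal{R}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\supp}{supp}

\title{On Proximity In $\Delta$-Modular Integer Linear Problems:\\
A Bound Linear In $\Delta$ And Polynomial In The Number Of Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an integer linear program $\min\{c^\top x \colon Ax=b,\ 0\le x\le u,\ x\in\ZZ^n\}$ with $m$ equations, and let $\Delta$ be the largest absolute value of an $m\times m$ minor of $A$. The known bounds, independent of $n$, on the distance from an optimal vertex of the relaxation to an optimal integer solution are either exponential in $m$ or at least quadratic in $\Delta$.

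In this paper, we prove a bound that is linear in $\Delta$ and polynomial in $m$. The distance is $O(m^{5/2}\sqrt{\log (2m)}\cdot\Delta)$ in the $l_\infty$-norm and $O(m^{7/2}\sqrt{\log (2m)}\cdot\Delta)$ in the $l_1$-norm. The result extends to problems with a group constraint and to problems in the canonical form, where it replaces the bound $m(2m+1)^m\Delta$ of Gribanov, Shumilov, Malyshev, and Pardalos. The proof counts vertices of zonotopal tilings and does not use the Steinitz lemma.

The same bounds hold for Graver basis elements. As an application, we determine the Davenport constants of the $m$-dimensional integer cubes of polynomial size and of the sign cube up to a factor $2^{o(m)}$. The previous gap was exponential.
\end{abstract}

\section{Introduction}

\subsection{Definitions And Notation}

We write $[n]=\{1,\dots,n\}$, and $\one_X$ is the indicator vector of $X\subseteq[n]$. The relation $y\sqsubseteq x$ means that $y_ix_i\ge0$ and $|y_i|\le|x_i|$ for all $i$. For an integer matrix $A$, let $\Delta_j(A)$ be the largest absolute value of a $j\times j$ minor, with $\Delta_0(A)=1$. If $A$ has rank $r$, then $\Delta(A)=\Delta_r(A)$, and $\Delta_{\gcd}(A)$ is the greatest common divisor of the $r\times r$ minors.

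\begin{definition}
Let $A\in\ZZ^{m\times n}$ have rank $m$. For a set $C$ of $m+1$ columns, the \emph{cofactor vector} $\lambda_C\in\ker A$ is defined by $h^\top\lambda_C=\det\binom{A_C}{h_C^\top}$ for all $h\in\RR^n$. We put
\[
\RC(A)=\conv\bigl(\{0\}\cup\{\pm\lambda_C\colon |C|=m+1\}\bigr),\qquad
\Delta(A,h)=\max_{\lambda\in\RC(A)}h^\top\lambda .
\]
Thus $\Delta(A,h)$ is the largest absolute value of an $(m+1)\times(m+1)$ minor of $\binom{A}{h^\top}$.
\end{definition}

A cofactor vector has at most $m+1$ nonzero entries, each of which is a minor of $A$ up to sign. Hence, for $\lambda\in\RC(A)$ and $1\le p\le\infty$,
\begin{equation}\label{eq:norms}
\|\lambda\|_p\le(m+1)^{1/p}\cdot\Delta(A),\qquad
\|\lambda\|_1\le(m+1)^{(m+1)/2}\cdot\Delta_1(A)^m .
\end{equation}
The second bound is Hadamard's inequality for $A_C$ with the row $\Delta_1(A)h_C^\top$ appended, where $h\in\{-1,1\}^n$.

\begin{definition}\label{def:const}
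For $m\ge1$, let $k=k(m)$ be the least positive integer such that
\[
k\ge16m^{3/2}(\beta+2),\quad\text{where }\beta=\sqrt{2\ln(16km)} .
\]
We put $M=k(m+1)$ and $\Gamma(m)=200M$.
\end{definition}

The function $k(m)$ is nondecreasing, $k\ge m$, and
\[
\Gamma(m)=O\bigl(m^{5/2}\sqrt{\log(2m)}\bigr).
\]

\subsection{The Problems And The Known Proximity Bounds}

We study the two formulations of Gribanov, Shumilov, Malyshev, and Pardalos \cite{GSMP}. Throughout, $m\ge1$.

\begin{definition}
Let $A\in\ZZ^{m\times n}$ and $G\in\ZZ^{(n-m)\times n}$ be such that $\binom AG$ is unimodular, and let $S$ be a nonsingular integer matrix of order $n-m$. The \emph{generalized problem in the standard form} is
\begin{equation}\label{SF}\tag{BILP-SF}
\min\bigl\{c^\top x\colon Ax=b,\ \ Gx\equiv g \ (\mathrm{mod}\ S\ZZ^{n-m}),\ \ 0\le x\le u,\ \ x\in\ZZ^n\bigr\}.
\end{equation}
For $A\in\ZZ^{(n+m)\times n}$ of rank $n$, the \emph{problem in the canonical form} is
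\begin{equation}\label{CF}\tag{BILP-CF}
\max\bigl\{c^\top x\colon b_l\le Ax\le b_r,\ \ x\in\ZZ^n\bigr\}.
\end{equation}
All data are integer, except that entries of $u$ may be $+\infty$ and entries of $b_l$ may be $-\infty$. The \emph{relaxation} is obtained by dropping the integrality condition and the congruence.
\end{definition}

The classical standard form is the case $S=I$. We write $\Delta=\Delta(A)$, and $\Delta^*=\Delta\cdot|\det S|$ for \ref{SF}. Given an optimal vertex $x^*$ of the relaxation, the proximity question asks how close to $x^*$ an optimal integer solution $z^*$ can be chosen. The known answers that do not depend on $n$ come from three arguments.

The first is the Steinitz lemma. Eisenbrand and Weismantel \cite{EW} used it to prove $\|z^*-x^*\|_1\le m(2m\Delta_1(A)+1)^m$ for $S=I$. Lee, Paat, Stallknecht, and Xu \cite{LPSX1} observed that a change of the norm gives $m(2m+1)^m\Delta$. For \ref{SF}, the main proximity theorem of \cite[Section~3.4]{GSMP} states that
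\begin{equation}\label{eq:old1}
\|z^*-x^*\|_1\le m\cdot(2m+1)^m\cdot\Delta^* .
\end{equation}

The second argument combines the theorem of Cook, Gerards, Schrijver, and Tardos \cite{CGST} with a bound on the number of distinct columns of $A$. For $S=I$, it gave $O(m^3\Delta^3)$ in \cite{LPSX2}. Building on \cite{AS}, Pribytkova, Gribanov, Taletskii, and Moiseev \cite{PGTM} recently bounded the number of distinct columns by $O(m^2\Delta)$, which yields
\begin{equation}\label{eq:old2}
\|z^*-x^*\|_1=O(m^3\cdot\Delta^2).
\end{equation}

The third argument uses sparsity and applies only in the absence of upper bounds. It gives
\begin{equation}\label{eq:old3}
\|z^*-x^*\|_1=O\bigl(m\cdot(m+\log\Delta^*)\cdot\Delta^*\bigr),
\end{equation}
see \cite{LPSX1} and \cite[Section~3.2]{GSMP}. A current account of the case without upper bounds is given by Kuhlmann and Xu \cite{KX}.

None of these bounds is both linear in $\Delta$ and subexponential in $m$. The purpose of this paper is to prove such a bound.

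\subsection{The Reduction To The Standard Form}

Results for \ref{SF} pass to \ref{CF} through the following statement.

\begin{lemma}[{\cite[Section~1.5]{GSMP}}]\label{lm:reduction}
For each instance of \ref{CF}, the substitution $\hat x=b_r-Ax$ transforms the problem and its relaxation into an instance of \ref{SF} and its relaxation. The new matrix $\hat A\in\ZZ^{m\times(n+m)}$ satisfies $\hat AA=0$, and $|\det S|=\Delta_{\gcd}(A)$. Moreover, if $I\subseteq[n+m]$ has $n$ elements and $J$ is its complement, then
\[
|\det A_{I*}|=\Delta_{\gcd}(A)\cdot|\det\hat A_{*J}| .
\]
\end{lemma}

\section{The Results And Their Relation To Earlier Papers}

\subsection{Results Of This Paper}

\begin{enumerate}
\item For \ref{SF}, we show that $z^*$ can be chosen so that
\[
z^*-x^*\in\Gamma(m)\cdot|\det S|\cdot\RC(A).
\]
In particular,
\[
\|z^*-x^*\|_\infty=O\bigl(m^{5/2}\sqrt{\log(2m)}\cdot\Delta^*\bigr),\qquad
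\|z^*-x^*\|_1=O\bigl(m^{7/2}\sqrt{\log(2m)}\cdot\Delta^*\bigr).
\]
This replaces the exponential factor in \eqref{eq:old1} by a polynomial, and it improves \eqref{eq:old2} by a factor of order $\Delta/\sqrt{m\log(2m)}$. The dependence on $\Delta$ is optimal. See Theorem~\ref{th:SF} and Remark~\ref{rm:lower}.

\item For \ref{CF}, we obtain the same bounds for $A(z^*-x^*)$, with $\Delta$ in place of $\Delta^*$. We also bound the variables themselves, without normalizing the system:
\[
\|z^*-x^*\|_\infty\le\Gamma(m)\cdot\Delta_{n-1}(A).
\]
This is the bound of \cite{CGST,CKPW} with the factor of order $n$ replaced by a polynomial in $m$. See Corollary~\ref{cor:CF}.

\item Every Graver basis element of $A$ lies in $\Gamma(m)\cdot\RC(A)$. The corresponding statement with the factor $1$ is a conjecture of Henk, Kuhlmann, and Weismantel \cite{HKW}, in the form discussed in \cite{KX}. It is known for $m=1$ \cite{Sis}. We therefore confirm the conjecture up to a polynomial factor. See Corollary~\ref{cor:Graver}.

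\item Kuhlmann, Oertel, and Wengiel \cite{KOW} recently estimated the Davenport constants of $\{-\rho,\dots,\rho\}^m$ and $\{-1,1\}^m$. Their upper and lower bounds differ by factors exponential in $m$. They point out that a conjectured dimension-free proximity bound would close these gaps. Our bound suffices: for polynomially bounded $\rho$, the two constants are
\[
\rho^m\,m^{m/2}\,2^{o(m)}\qquad\text{and}\qquad m^{m/2}\,2^{-m+o(m)} .
\]
See Corollary~\ref{cor:Dav}.
\end{enumerate}

We do not claim that the exponent of $m$ is sharp, and the older bounds remain useful in two ranges. The bound \eqref{eq:old2} is at least as good as ours when $\Delta=O(\sqrt{m\log(2m)})$. Without upper bounds on the variables, so is \eqref{eq:old3} when $\log\Delta^*=O(\Gamma(m))$.

\subsection{Other Related Work}

For $S=I$ and no upper bounds, sharp proximity results are known for $m=1$ in all $l_p$-norms and for $m=2$ in the $l_\infty$-norm \cite{KX}. For the same class, Aliev, Averkov, Jones, and Oertel \cite{AAJO} give an optimal Euclidean bound in terms of $\sqrt{\det(AA^\top)}$, a parameter that grows with $n$. The Euclidean Steinitz estimate of the preprint \cite{OAI} bounds the Davenport constant of $\{-\rho,\dots,\rho\}^m$ by $2^{O(m)}\rho^mm^{m/2}$, see \cite[Remark~3.5]{KOW}. This still leaves an exponential gap.

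Several ingredients of our proof are known. The reduction of proximity to the absence of cycles follows \cite{CGST,EW,GSMP}. The observation that consecutive blocks of a zero-sum free sequence generate disjoint sets of subset sums is classical, see \cite[Chapter~5]{GH}. Tilings of zonotopes by parallelepipeds go back to Shephard \cite{She}. Bases of large determinant are used to control the other columns in \cite{LPSX1,GSMP}. Rounding that preserves a unimodular part of the constraints appears in \cite{PSW,KOW}.

\section{Zero-Sum Free Sets Of Columns}\label{sec:main}

In this section, $A\in\ZZ^{m\times n}$ has rank $m$ and columns $a_1,\dots,a_n$. We fix $h\in\RR^n$ and put $D=\Delta(A,h)$. Each column carries a label $g_i$ from a finite Abelian group $\GC$. A set $X\subseteq[n]$ is \emph{zero-sum free} if no nonempty $X'\subseteq X$ satisfies both $\sum_{i\in X'}a_i=0$ and $\sum_{i\in X'}g_i=0$.

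For $X\subseteq[n]$, let $\LC(X)$ be the span of the columns in $X$, and let $r(X)$ be its dimension. Writing these columns in a basis of the lattice $\ZZ^m\cap\LC(X)$ gives an integer matrix $\bar A_X$ with $r(X)$ rows. We put
\[
D(X)=\Delta(\bar A_X,h_X),\qquad F(X)=\max\{h^\top x\colon Ax=0,\ 0\le x\le\one_X\}.
\]
For a linearly independent set $B$, we put $\delta(B)=|\det\bar A_B|\ge1$. An empty determinant equals $1$, so $D(X)=\max_{i\in X}|h_i|$ when $X$ is nonempty and $r(X)=0$.

All our results follow from the next theorem.

\begin{theorem}\label{th:main}
If $X$ is zero-sum free, then $F(X)\le180\cdot M\cdot D(X)\cdot|\GC|$.
\end{theorem}

The plan of the proof is as follows. We reach an optimal vector for $F(X)$ in steps, each of which forces at most $M$ further coordinates to equal $1$. If a step increases the objective by much, then a related linear program has optimal bases of small determinant. Such bases are small tiles of a zonotope, so the step generates a dense set of subset sums near the origin. Distant steps generate disjoint sets, and hence the total increase is bounded.

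\subsection{Linear Programs Over Boxes And Heavy Sets}

Let $T$ be a set of $m-r(X)$ columns that are independent modulo $\LC(X)$. Their images in the lattice $\ZZ^m/(\ZZ^m\cap\LC(X))$ have an absolute determinant $q(T)\ge1$, which is an integer. Suppose that $B,C\subseteq X$ both span $\LC(X)$, with $|B|=r(X)$ and $|C|=r(X)+1$. A block-triangular decomposition gives
\begin{equation}\label{eq:block}
|\det A_{B\cup T}|=q(T)\,\delta(B),\qquad D(C\cup T)=q(T)\,D(C).
\end{equation}
Applying this inside $\LC(X')$, we see that $D(X)\le D(X')\le D$ whenever $X\subseteq X'$.

For an independent set $B$ and $v\in\LC(B)$, we write $A_B^{-1}v$ for the unique $x\in\RR^n$ supported on $B$ with $Ax=v$.

Let $Q\subset\RR^n$ be a box, that is, a product of compact intervals. Its \emph{free set} $E$ consists of the coordinates whose intervals have positive length. Consider the program
\begin{equation}\label{eq:LP}
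\min\{h^\top x\colon Ax=b,\ x\in Q\}.
\end{equation}
A basis $B\subseteq E$ of $\LC(E)$ defines reduced costs $\bar h_i=h_i-h^\top A_B^{-1}a_i$ for $i\in E$. Let $Q_B$ be the face of $Q$ on which $\sum_{i\in E}\bar h_ix_i$ is minimal. By linear programming duality, every $b\in AQ$ lies in some $AQ_B$. We then call $B$ \emph{optimal for $b$}, and the optimal solutions of \eqref{eq:LP} are exactly the points $x\in Q_B$ with $Ax=b$. Below, $\dist$ denotes the $l_1$-distance.

\begin{lemma}\label{lm:sens}
Let $x$ be an optimal solution of \eqref{eq:LP}, and let $B$ be optimal for $b$. Then every $x'\in\RR^n$ with $Ax'=b$ satisfies
\[
h^\top x\le h^\top x'+\frac{D}{\delta(B)}\dist(x',Q)\le h^\top x'+D\cdot\dist(x',Q).
\]
\end{lemma}

\begin{proof}
Extend $B$ to a basis $\hat B$ of $\RR^m$, and put $\bar h_i=h_i-h^\top A_{\hat B}^{-1}a_i$ for all $i\in[n]$. On $E$, this agrees with the previous definition. By the Schur complement formula and \eqref{eq:block}, we have $|\bar h_i|\le D/|\det A_{\hat B}|\le D/\delta(B)$. Let $x''\in Q$ be nearest to $x'$. The vector $h-\bar h$ lies in the row space of $A$, and $x$ minimizes $\bar h^\top x$ over $Q$. Therefore
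\[
h^\top(x-x')=\bar h^\top(x-x')\le\bar h^\top(x''-x')\le\|\bar h\|_\infty\dist(x',Q).\qedhere
\]
\end{proof}

\begin{definition}
A set $C\subseteq[n]$ is \emph{heavy} if $|C|=r(C)+1$ and $D(C)>D/2$. An independent set $B$ is \emph{good} if $\|A_{\hat B}^{-1}a_i\|_\infty\le4$ for every $i\in[n]$ and every basis $\hat B$ of $\RR^m$ with $B\subseteq\hat B\subseteq[n]$.
\end{definition}

An independent superset of a good set is good. A set $X$ without heavy subsets has $D(X)\le D/2$.

\begin{lemma}\label{lm:heavy}
Let $C$ be heavy. Then:
\begin{enumerate}
\item the set $C\cup T$ is heavy for every $T$ that is independent modulo $\LC(C)$;
\item any $m-r(C)$ columns of $A$ have determinant $0$ or $\pm1$ in $\ZZ^m/(\ZZ^m\cap\LC(C))$;
\item the set $C$ contains a good basis of $\LC(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statement 1 follows from the monotonicity of $D(\cdot)$. For Statement 2, formula \eqref{eq:block} gives $q(T)\le D/D(C)<2$.

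For Statement 3, let $\sum_{i\in C}\lambda_ia_i=0$ be a nontrivial relation. Choose $i_0$ with the largest $|\lambda_i|$, and put $B=C\setminus\{i_0\}$. Then $B$ is a basis of $\LC(C)$, and $\|A_B^{-1}a_{i_0}\|_\infty\le1$. Let $B\cup T$ be a basis of $\RR^m$. The minor of $\binom A{h^\top}$ on $C\cup T$ exceeds $D/2$ in absolute value. By Cramer's rule, each $a_i$ is a combination of the columns in $C\cup T$ with coefficients in $[-2,2]$. After eliminating $a_{i_0}$, the coefficients lie in $[-4,4]$.
\end{proof}

\subsection{Counting The Vertices Of A Tiling}

By John's theorem \cite{John}, there is an inner product on $\RR^m$ for which $\conv\{\pm a_1,\dots,\pm a_n\}$ lies in the unit ball and contains the ball of radius $1/\sqrt m$. In the rest of this section, the length $|v|$ of a vector and orthogonality refer to this inner product. Thus $|a_i|\le1$, and every good set $B$ satisfies
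\begin{equation}\label{eq:good}
\|A_B^{-1}v\|_\infty\le4\sqrt m\,|v|\qquad\text{for all }v\in\LC(B).
\end{equation}

Let $\LC\subseteq\RR^m$ be a subspace with a lattice $\Lambda$ of full rank. Unless stated otherwise, $\Lambda=\ZZ^m\cap\LC$. We normalize the Lebesgue measure on $\LC$ so that $\Lambda$ has covolume $1$. Let $\varphi_\LC$ be the probability density on $\LC$ proportional to $\exp(-|v|^2/(2m^2))$. The space $\{0\}$ has measure $1$, and there $\varphi_\LC(0)=1$.

\begin{lemma}\label{lm:gauss}
The function $\varphi=\varphi_\LC$ has the following properties.
\begin{enumerate}
\item If $\varepsilon\in\LC$ is a random vector with $\EE\,\varepsilon=0$ and $|\varepsilon|\le sm$, then $\EE\,\varphi(p+\varepsilon)\ge e^{-s^2/2}\varphi(p)$ for all $p\in\LC$.
\item If $\LC$ is spanned by vectors of $\Lambda$ of length at most $1$, then the sum of $\varphi$ over any translate of $\Lambda$ in $\LC$ is at most $e^{1/8}$.
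\item If a parallelepiped in $\LC$ has edges of length at most $1$ and center $p$ with $|p|\le3.5\,m^{3/2}$, then the mean value of $\varphi$ on it is at most $e^{0.52}\varphi(p)$.
\end{enumerate}
\end{lemma}

The proof is given in the Appendix.

We call $h$ \emph{generic} if $h^\top\lambda\ne0$ for every nonzero $\lambda\in\ker A$ of inclusion-minimal support.

\begin{lemma}\label{lm:tiles}
Let $h$ be generic. Let $Q$ be a box with free set $E$ whose free intervals all equal $[0,1]$, and put $\LC=\LC(E)$. Let $o\in AQ$, and let $\Omega\subset\LC$ be a compact subset of the ball $|\xi|\le3m^{3/2}$ with $o+\Omega\subseteq AQ$. For $\xi\in\Omega$, put $\delta_\xi=\delta(B)$, where $B$ is optimal for $o+\xi$.

Then there is a set $Y$ of vertices of $Q$ such that $A$ is injective on $Y$, each point $Ay-o$ with $y\in Y$ is within Euclidean distance $m$ of $\Omega$, and
\[
\int_\Omega\frac{\varphi_\LC(\xi)}{\delta_\xi}\,d\xi\le2\sum_{y\in Y}\varphi_\LC(Ay-o).
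\]
\end{lemma}

\begin{proof}
Since $h$ is generic, $\bar h_i\ne0$ for all $i\in E\setminus B$. Hence the free set of $Q_B$ is exactly $B$, and the \emph{tile} $T_B=AQ_B-o$ is a parallelepiped of volume $\delta(B)$ with edges $a_i$, $i\in B$. Each program \eqref{eq:LP} then has a unique optimal solution. It follows that $A$ is injective on $\bigcup_BQ_B$, and that the tiles have disjoint interiors in $\LC$. In particular, $\delta_\xi$ is uniquely determined almost everywhere. Let $Y$ consist of all vertices of those faces $Q_B$ whose tiles meet $\Omega$. A tile has diameter at most $m$, which gives the distance claim.

The case $\LC=\{0\}$ is immediate. Otherwise, choose $\theta\in\LC$ that is not parallel to any facet of a tile. Each tile has exactly one vertex $s_B^+$ such that $s_B^++t\theta$ is in the interior of the tile for all small $t>0$. The opposite vertex $s_B^-$ has the same property for $-\theta$. Since the interiors are disjoint, both maps $B\mapsto s_B^+$ and $B\mapsto s_B^-$ are injective.

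Suppose that $T_B$ meets $\Omega$, and let $p$ be its center. Then $|p|\le3.5\,m^{3/2}$ and $|s_B^\pm-p|\le m/2$. Statements 3 and 1 of Lemma~\ref{lm:gauss} give
\[
\frac1{\delta(B)}\int_{T_B}\varphi_\LC\le e^{0.52}\varphi_\LC(p)\le e^{0.52+1/8}\cdot\frac{\varphi_\LC(s_B^+)+\varphi_\LC(s_B^-)}2 .
\]
It remains to sum over these tiles and to note that $e^{0.645}<2$.
\end{proof}

\subsection{A Chain Of Partial Solutions}\label{subs:chain}

In this subsection and the next one, $h$ is generic and $D>0$. Fix an optimal vertex $w$ of the program defining $F([n])$. It has at most $m$ fractional coordinates. For $P\subseteq[n]$, let $w_P\in\RR^n$ agree with $w$ on $P$ and vanish elsewhere.

\begin{definition}
A \emph{state} is a pair $(P,\pi)$ such that $\{i\colon w_i<1\}\subseteq P\subseteq[n]$, $A\pi=0$, $0\le\pi\le w_P$, and $\pi$ differs from $w_P$ in at most $m$ coordinates.
\end{definition}

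Every state satisfies
\begin{equation}\label{eq:state}
\|w_P-\pi\|_1\le m\qquad\text{and}\qquad|Aw_P|=|A(w_P-\pi)|\le m .
\end{equation}

\paragraph{Forcing.} To \emph{force} a set $R\subseteq[n]\setminus P$, we take an optimal vertex $\pi'$ of
\begin{equation}\label{eq:force}
\min\{h^\top x\colon Ax=0,\ w_{P\cup R}\le x\le w\}
\end{equation}
and put $P'=P\cup R\cup\supp\pi'$. The program is feasible, since $w$ satisfies its constraints. At most $m$ coordinates of $\pi'$ lie strictly between their bounds, so $(P',\pi')$ is a state. The \emph{cost} of the operation is $h^\top(\pi'-\pi)$. Lemma~\ref{lm:sens} with $x'=\pi$ shows that
\begin{equation}\label{eq:trivial}
h^\top(\pi'-\pi)\le(|R|+m)\cdot D .
\end{equation}

\paragraph{Cleaning.} A state is \emph{clean} if $U=[n]\setminus P$ contains $k$ disjoint bases of $\LC(U)$. By Edmonds' base packing theorem \cite{Edm}, this holds if and only if
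\[
|U\setminus U'|\ge k\cdot\bigl(r(U)-r(U')\bigr)\qquad\text{for all }U'\subseteq U .
\]
If some $U'$ violates the inequality, we force $U\setminus U'$. The rank of the complement of $P$ then drops by at least $d=r(U)-r(U')\ge1$, and the cost is at most $(kd+m)D$. We repeat this until the state is clean. The set $P$ only grows during our construction, so all cleaning operations together cost at most
\begin{equation}\label{eq:clean}
(km+m^2)\cdot D\le2MD .
\end{equation}

\paragraph{Main steps.} We start from the state $(\{i\colon w_i<1\},0)$ and clean it to obtain $(P_0,\pi_0)$. Given a clean state $(P_j,\pi_j)$, put $\LC_j=\LC([n]\setminus P_j)$ and $r_j=\dim\LC_j$. If $[n]\setminus P_j$ does not contain $k$ disjoint heavy sets, we put $N=j$ and stop.

Otherwise, take $k$ disjoint heavy sets and $k$ disjoint bases of $\LC_j$ in $[n]\setminus P_j$. Using Lemma~\ref{lm:heavy}, extend the $l$-th heavy set by elements of the $l$-th basis to a heavy set $C_{j,l}$ that spans $\LC_j$. Choose a good basis $B_{j,l}\subset C_{j,l}$ of $\LC_j$. Put $R_j=\bigcup_{l=1}^kC_{j,l}$. Then $1\le|R_j|\le M$, and
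\begin{equation}\label{eq:two}
\text{each index lies in at most two of the sets }B_{j,1},\dots,B_{j,k}.
\end{equation}
We force $R_j$, denote the resulting vector by $\pi_j'$, and clean the new state to obtain $(P_{j+1},\pi_{j+1})$. The cost of this main step is $f_j=h^\top(\pi_j'-\pi_j)$.

The process stops, since $P_j$ grows strictly. Note that $R_j\subseteq P_{j+1}\setminus P_j$, $\supp\pi_j'\subseteq P_{j+1}$, and $\LC_0\supseteq\LC_1\supseteq\cdots$. If $N\ge1$, we put $\LC_*=\LC_{N-1}$ and $\varphi_*=\varphi_{\LC_*}$. The space $\LC_*$ is spanned by a heavy set.

\subsection{An Expensive Step Generates Many Subset Sums}

\begin{lemma}\label{lm:key}
For each $j$ with $2\le j\le N-2$, there is a set $Y_j\subset w+\ZZ^n$ such that:
\begin{enumerate}
\item $w_{P_{j-2}\cup R_j}\le y\le w_{P_{j+2}}$ for all $y\in Y_j$;
\item $A$ maps $Y_j$ injectively into $\ZZ^m\cap\LC_*$;
\item $\displaystyle f_j\le\frac k2(r_{j-1}-r_{j+1})\,D+16MD\sum_{y\in Y_j}\varphi_*(Ay)$.
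\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Step 1: the box.} Put $\LC=\LC_{j-1}$. For each $l\in[k]$, extend $B_{j+1,l}$ to a basis $B_l$ of $\LC$ by $r_{j-1}-r_{j+1}$ elements of $B_{j-1,l}$. Let $O\subseteq R_{j-1}$ be the set of all added elements, so that $|O|\le k(r_{j-1}-r_{j+1})$. The sets $B_l$ are good and lie in $O\cup R_{j+1}$. By \eqref{eq:two}, each index lies in at most two of them.

Put $E=O\cup\bigl(P_{j+2}\setminus(P_j\cup R_j)\bigr)$, and define the box $Q$ by
\[
0\le x_i\le1\ \text{ on }E,\qquad x_i=w_i\ \text{ on }(P_j\cup R_j)\setminus O,\qquad x_i=0\ \text{ outside }P_{j+2}.
\]
Since $B_1\subseteq E\subseteq[n]\setminus P_{j-1}$, we have $\LC(E)=\LC$. The point
\[
x^\circ=\tfrac12(\pi_j'+\pi_{j+1}'-\one_O)
\]
lies in $Q$ and equals $1/2$ on $O\cup R_{j+1}$. Put $o=Ax^\circ=-\frac12A\one_O\in\LC$.

Let $\WC$ be the orthogonal complement of $\LC_*$ in $\LC$, and let $\xi^\perp$ be the projection of $\xi\in\LC$ onto $\WC$. With $\beta$ from Definition~\ref{def:const}, let $\Omega$ be the set of $\xi\in\LC$ such that $|\xi|\le3m^{3/2}$ and, for all $l\in[k]$,
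\[
\|A_{B_l}^{-1}\xi\|_\infty\le4m^{3/2}\beta,\qquad\|A_{B_{j-2,l}}^{-1}\xi^\perp\|_\infty\le4m^{3/2}\beta .
\]
The set $\Omega$ is compact and symmetric about the origin.

Let $\xi$ be random with density $\varphi_\LC$. Since $\EE|\xi|^2\le m^3$, the condition on $|\xi|$ fails with probability at most $1/9$. The other conditions involve at most $2km$ centered Gaussian variables. By \eqref{eq:good}, their standard deviations are at most $4m^{3/2}$. Hence one of these conditions fails with probability at most $2km\cdot2e^{-\beta^2/2}=1/4$. Therefore $\int_\Omega\varphi_\LC\ge1/2$.

For $\xi\in\Omega$, put $\eta(\xi)=\frac1k\sum_lA_{B_l}^{-1}\xi$. Then
\[
A\eta(\xi)=\xi,\qquad\|\eta(\xi)\|_\infty\le\frac{8m^{3/2}\beta}k\le\frac12,\qquad\|\eta(\xi)\|_1\le\frac{km}2 .
\]
Thus $x^\circ+\eta(\xi)\in Q$. This shows that $o+\Omega\subseteq AQ$, so Lemma~\ref{lm:tiles} applies. We use its notation $\delta_\xi$ and its set $Y$.

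\medskip\noindent
\textbf{Step 2: from the cost to the tiles.} Fix $\xi\in\Omega$, and let $x_\pm$ be the optimal solutions of \eqref{eq:LP} for $b=o\pm\xi$. The points $x'_\pm=\pi_j-\frac12\one_O\pm\eta(\xi)$ satisfy $Ax'_\pm=o\pm\xi$. By \eqref{eq:state},
\[
\dist(x'_\pm,Q)\le(m+|R_j|)+\frac{|O|}2+\frac{km}2\le M+m+km\le2M .
\]
Apply Lemma~\ref{lm:sens} for both signs and take the average. The terms with $\eta(\xi)$ cancel, and the point $x''=\frac12(x_++x_-+\one_O)$ satisfies
\[
h^\top x''\le h^\top\pi_j+MD\Bigl(\frac1{\delta_\xi}+\frac1{\delta_{-\xi}}\Bigr).
\]
On the other hand, $Ax''=0$, and $x''$ violates the bounds $w_{P_j\cup R_j}\le x\le w$ only on $O$, by at most $1/2$ in each coordinate. Lemma~\ref{lm:sens}, applied to the program \eqref{eq:force} that defines $\pi_j'$, gives $h^\top\pi_j'\le h^\top x''+\frac12|O|D$. Consequently,
\[
f_j-\tfrac12|O|D\le MD\Bigl(\frac1{\delta_\xi}+\frac1{\delta_{-\xi}}\Bigr).
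\]
We integrate this over $\Omega$ with the weight $\varphi_\LC$ and apply Lemma~\ref{lm:tiles}:
\begin{equation}\label{eq:step2}
f_j-\tfrac12|O|D\le4MD\int_\Omega\frac{\varphi_\LC(\xi)}{\delta_\xi}\,d\xi\le8MD\sum_{y\in Y}\varphi_\LC(Ay-o).
\end{equation}
Note that $Y\subset w+\ZZ^n$. Since $Aw=0$, this gives $AY\subset\ZZ^m\cap\LC$.

\medskip\noindent
\textbf{Step 3: the choice of a slice.} Equip $\WC$ with the projection of the lattice $\ZZ^m\cap\LC$. The covolume of $\ZZ^m\cap\LC$ is the product of the covolumes of this projection and of $\ZZ^m\cap\LC_*$. Hence
\[
\varphi_\LC(p)=\varphi_*(p-p^\perp)\cdot\varphi_\WC(p^\perp).
\]
The projections of the columns in $E$ are lattice vectors of length at most $1$ that span $\WC$. The points $(Ay-o)^\perp$ lie in one translate of the lattice of $\WC$. By Statement 2 of Lemma~\ref{lm:gauss}, there is $\zeta\in\WC$ for which the set $Y'=\{y\in Y\colon(Ay-o)^\perp=\zeta\}$ is nonempty and
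\begin{equation}\label{eq:step3}
\sum_{y\in Y}\varphi_\LC(Ay-o)\le e^{1/8}\sum_{y\in Y'}\varphi_*(Ay-o-\zeta).
\end{equation}
By Lemma~\ref{lm:tiles}, we have $|\zeta-\xi^\perp|\le m$ for some $\xi\in\Omega$.

\medskip\noindent
\textbf{Step 4: moving the slice to $\LC_*$.} Put $K=P_j\setminus(P_{j-2}\cup O)$. This set contains $R_{j-2}$, and every $y\in Y$ equals $1$ on it. Let
\[
v=A\one_{P_j\setminus P_{j-2}}=Aw_{P_j}-Aw_{P_{j-2}} .
\]
Then $v\in\LC_{j-2}$ and $A\one_K=v+2o$. Moreover, $|v|\le2m$ by \eqref{eq:state}. Consider
\[
t^\circ=\tfrac12\one_K+\frac1k\sum_{l=1}^kA_{B_{j-2,l}}^{-1}\bigl(\zeta-\tfrac12v\bigr).
\]
We have $|\zeta-\frac12v-\xi^\perp|\le2m$. By \eqref{eq:good}, \eqref{eq:two}, and the definition of $\Omega$, the second summand has $l_\infty$-norm at most
\[
\frac2k\bigl(4m^{3/2}\beta+8m^{3/2}\bigr)\le\frac12 .
\]
Thus $t^\circ$ belongs to the polytope $\{t\colon At=o+\zeta,\ 0\le t\le\one_K\}$. Let $t'$ be a vertex of this polytope. It has at most $m$ fractional coordinates.

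For $y\in Y'$, the vector $At'$ is congruent modulo $\LC_*$ to the integer vector $Ay$. By Statement 2 of Lemma~\ref{lm:heavy} and Cramer's rule, the polytope
\[
\{t\colon A(t-t')\in\LC_*,\ \lfloor t'\rfloor\le t\le\lceil t'\rceil\}
\]
therefore has integer vertices. Hence there is a random vertex $t$ of it with $\EE\,t=t'$. The vector $\varepsilon=A(t'-t)$ lies in $\LC_*$, has mean zero, and satisfies $|\varepsilon|\le m$. For $y\in Y'$, we have
\[
A(y-t)=(Ay-o-\zeta)+\varepsilon\in\LC_* .
\]
By Statement 1 of Lemma~\ref{lm:gauss}, some realization of $t$ satisfies
\begin{equation}\label{eq:step4}
\sum_{y\in Y'}\varphi_*(Ay-o-\zeta)\le e^{1/2}\sum_{y\in Y'}\varphi_*(A(y-t)).
\end{equation}
Put $Y_j=Y'-t$. Since $t$ is a $0/1$ vector supported on $K$, Statements 1 and 2 hold. Statement 3 follows from \eqref{eq:step2}, \eqref{eq:step3}, \eqref{eq:step4}, and $e^{5/8}<2$.
\end{proof}

\subsection{Proof Of Theorem \ref{th:main}}

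Both sides of the claimed inequality are continuous in $h$, so we may assume that $h$ is generic. We use induction on $|X|$, simultaneously for all matrices.

If $D(X)=0$, then $h_X$ lies in the row space of $A_X$, and $F(X)=0$. If $r(X)=0$, then the partial sums of the labels are distinct. Hence $|X|<|\GC|$ and $F(X)\le|\GC|\cdot D(X)$. In the remaining case, we replace $A$ by $\bar A_X$. Since $M$ is nondecreasing in $m$, it suffices to treat $X=[n]$ with $D>0$. We construct the chain of Subsection~\ref{subs:chain}.

\paragraph{The inner steps.} Let $2\le j<j'\le N-2$ with $j'\ge j+4$, and let $y\in Y_j$ and $y'\in Y_{j'}$. Then
\[
y\le w_{P_{j+2}}\le w_{P_{j'-2}}\le y' .
\]
On $R_{j'}$, the vector $y$ vanishes and $y'$ equals $1$. Hence $y'-y$ is a nonzero $0/1$ vector. Since $[n]$ is zero-sum free, the map
\[
y\mapsto\Bigl(Ay,\ \sum_i(y_i-w_i)g_i\Bigr)\in(\ZZ^m\cap\LC_*)\times\GC
\]
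takes different values at $y$ and $y'$. It is also injective on each $Y_j$. Thus it is injective on the disjoint union of the sets $Y_j$ with $j$ in a fixed residue class modulo $4$. Statement 2 of Lemma~\ref{lm:gauss} now gives
\[
\sum_{j=2}^{N-2}\sum_{y\in Y_j}\varphi_*(Ay)\le4e^{1/8}|\GC| .
\]
The differences $r_{j-1}-r_{j+1}$ sum to at most $2m$. By Lemma~\ref{lm:key},
\[
\sum_{j=2}^{N-2}f_j\le kmD+64e^{1/8}MD|\GC|\le74MD|\GC| .
\]

\paragraph{The other operations.} There are at most three other main steps. By \eqref{eq:trivial}, each of them costs at most $2MD$. Adding the cleaning cost \eqref{eq:clean}, we obtain
\[
h^\top\pi_N\le82MD|\GC| .
\]

\paragraph{The remainder.} Choose a maximal family of disjoint heavy subsets of $[n]\setminus P_N$. It has fewer than $k$ members, so its union $Z$ has at most $M$ elements. The set $X'=[n]\setminus(P_N\cup Z)$ has no heavy subsets. Therefore $D(X')\le D/2$, and in particular $X'\ne[n]$.

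The vector $w-\pi_N$ lies in $\ker A$, and its distance from the box $0\le x\le\one_{X'}$ is at most $M+m\le2M$. Lemma~\ref{lm:sens} for $-h$ gives $h^\top(w-\pi_N)\le F(X')+2MD$. By the induction hypothesis,
\[
F([n])=h^\top w\le84MD|\GC|+180M\cdot\frac D2\cdot|\GC|\le180MD|\GC| .
\]
This proves Theorem~\ref{th:main}.\qed

\section{Proximity Bounds For The \ref{SF} And \ref{CF} Problems}

We first restate Theorem~\ref{th:main} for vectors with arbitrary signs and multiplicities.

\begin{lemma}\label{lm:signed}
Let $A\in\ZZ^{m\times n}$ have rank $m$, and let $g_1,\dots,g_n$ be elements of a finite Abelian group $\GC$. Let $d\in\ker A$ and $d'\in\ZZ^n$ satisfy $d'\sqsubseteq d$ and $\|d-d'\|_1\le m$. Suppose that no nonzero integer vector $y\sqsubseteq d'$ satisfies $Ay=0$ and $\sum_iy_ig_i=0$. Then
\[
d\in\Gamma(m)\cdot|\GC|\cdot\RC(A).
\]
\end{lemma}

\begin{proof}
Fix $h\in\RR^n$, and choose signs $\sigma_i\in\{-1,1\}$ with $\sigma_id_i\ge0$. For each $i$, take $|d_i'|+1$ copies of the triple $(\sigma_ia_i,\sigma_ih_i,\sigma_ig_i)$. These copies form a labeled matrix $A'$ of rank $m$ and a vector $h'$, with $\Delta(A',h')=\Delta(A,h)$. Let $X$ consist of the first $|d_i'|$ copies for each $i$. By assumption, $X$ is zero-sum free.

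Let $x'$ equal $1$ on $X$ and $|d_i-d_i'|$ on the last copy of the $i$-th triple. Then $A'x'=0$ and $(h')^\top x'=h^\top d$. The distance from $x'$ to the box $0\le x\le\one_X$ is at most $m$. Lemma~\ref{lm:sens} for $-h'$ and Theorem~\ref{th:main} give
\[
h^\top d\le F(X)+m\cdot\Delta(A,h)\le\Gamma(m)\cdot|\GC|\cdot\Delta(A,h).
\]
Since $h$ is arbitrary and $\Delta(A,\cdot)$ is the support function of $\RC(A)$, the claim follows.
\end{proof}

\begin{theorem}\label{th:SF}
Suppose that the \ref{SF} problem has an optimal solution. For every optimal vertex $x^*$ of its relaxation, there is an optimal integer solution $z^*$ such that
\[
z^*-x^*\in\Gamma(m)\cdot|\det S|\cdot\RC(A).
\]
In particular, for all $1\le p\le\infty$,
\begin{gather*}
\|z^*-x^*\|_p\le(m+1)^{1/p}\cdot\Gamma(m)\cdot\Delta^*,\\
\|z^*-x^*\|_1\le\Gamma(m)\cdot(m+1)^{(m+1)/2}\cdot\Delta_1(A)^m\cdot|\det S| .
\end{gather*}
\end{theorem}

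\begin{proof}
Let $\GC=\ZZ^{n-m}/S\ZZ^{n-m}$, and let $g_i$ be the class of the $i$-th column of $G$. Choose an optimal solution $z^*$ nearest to $x^*$ in the $l_1$-norm, and put $d=z^*-x^*$.

We use the cycle argument of \cite{EW,GSMP}. Suppose that a nonzero integer vector $y\sqsubseteq d$ satisfies $Ay=0$ and $\sum_iy_ig_i=0$. Then $x^*+y$ is feasible for the relaxation, so $c^\top y\ge0$. The point $z^*-y$ is feasible for \ref{SF}, and hence it is optimal. It is nearer to $x^*$ than $z^*$, which is a contradiction.

Let $d'$ be obtained by rounding the entries of $d$ towards zero. The vertex $x^*$ has at most $m$ fractional coordinates, so $\|d-d'\|_1\le m$. The theorem now follows from Lemma~\ref{lm:signed} and \eqref{eq:norms}.
\end{proof}

\begin{remark}\label{rm:lower}
The linear dependence on $\Delta$ cannot be improved; for $m=1$ this is due to \cite{AHO}, see also \cite{KX}. Indeed, minimize $x_1$ subject to
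\[
\Delta x_0+x_1=\Delta-1,\qquad x_1=x_2=\dots=x_m,\qquad x\ge0 .
\]
The maximal minors of this system are $1$ and $\Delta$ in absolute value. The relaxation has the optimal vertex $(1-1/\Delta,0,\dots,0)$, and the only integer solution is $(0,\Delta-1,\dots,\Delta-1)$. Their $l_1$-distance is at least $m(\Delta-1)$.
\end{remark}

\begin{corollary}\label{cor:CF}
Suppose that the \ref{CF} problem has an optimal solution. For every optimal vertex $x^*$ of its relaxation, there is an optimal integer solution $z^*$ such that, for all $1\le p\le\infty$ and $\alpha\in\RR^n$,
\begin{gather*}
\|A(z^*-x^*)\|_p\le(m+1)^{1/p}\cdot\Gamma(m)\cdot\Delta,\\
|\alpha^\top(z^*-x^*)|\le\Gamma(m)\cdot\max_{|I|=n-1}\Bigl|\det\binom{A_{I*}}{\alpha^\top}\Bigr| .
\end{gather*}
In particular, $\|z^*-x^*\|_\infty\le\Gamma(m)\cdot\Delta_{n-1}(A)$.
\end{corollary}

\begin{proof}
Lemma~\ref{lm:reduction} and Theorem~\ref{th:SF} give an optimal solution $z^*$ with
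\[
A(z^*-x^*)\in\Gamma(m)\cdot\Delta_{\gcd}(A)\cdot\RC(\hat A).
\]
Since $\Delta_{\gcd}(A)\cdot\Delta(\hat A)=\Delta$, the first bound follows from \eqref{eq:norms}.

Let $\lambda_C\ne0$ be a cofactor vector of $\hat A$, and let $I$ be the complement of $C$. Define $v_I\in\ZZ^n$ by $\alpha^\top v_I=\det\binom{A_{I*}}{\alpha^\top}$ for all $\alpha$. The vector $Av_I$ lies in $\ker\hat A$ and is supported on $C$, so it is a multiple of $\lambda_C$. Comparing entries by Lemma~\ref{lm:reduction}, we find that $Av_I=\pm\Delta_{\gcd}(A)\,\lambda_C$. Since $A$ is injective, $z^*-x^*$ lies in $\Gamma(m)\cdot\conv\{\pm v_I\colon|I|=n-1\}$. This proves the second bound. Taking unit vectors for $\alpha$ gives the last one.
\end{proof}

\section{Applications To Graver Bases And Davenport Constants}

The \emph{Graver basis} of $A$ consists of the $\sqsubseteq$-minimal nonzero vectors of $\ZZ^n\cap\ker A$. For their $l_1$-norm, the Steinitz argument and the column argument give $(2m+1)^m\Delta$ and $O(m^3\Delta^2)$, respectively; see \cite{LPSX2,PGTM}.

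\begin{corollary}\label{cor:Graver}
Let $A\in\ZZ^{m\times n}$ have rank $m$. Every element $d$ of its Graver basis lies in $\Gamma(m)\cdot\RC(A)$. In particular,
\[
\|d\|_\infty\le\Gamma(m)\cdot\Delta,\qquad\|d\|_1\le(m+1)\cdot\Gamma(m)\cdot\Delta .
\]
\end{corollary}

\begin{proof}
Obtain $d'$ by moving one nonzero entry of $d$ one unit towards zero. By the minimality of $d$, Lemma~\ref{lm:signed} applies with the trivial group.
\end{proof}

The \emph{Davenport constant} $\mathsf D(V)$ of a finite set $V\subset\ZZ^m$ is the largest length of a zero-sum sequence over $V$ that has no nonempty proper zero-sum subsequence. We use the following lower bounds.

\begin{theorem}[Kuhlmann, Oertel, and Wengiel \cite{KOW}]\label{th:KOW}
Fix $\tau>0$. As $m\to\infty$, uniformly over the integers $1\le\rho\le m^\tau$,
\[
\mathsf D(\{-\rho,\dots,\rho\}^m)\ge2^{-o(m)}\rho^mm^{m/2},\qquad
\mathsf D(\{-1,1\}^m)\ge2^{-o(m)}\frac{m^{m/2}}{2^{m-1}} .
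\]
\end{theorem}

\begin{corollary}\label{cor:Dav}
For all integers $m,\rho\ge1$,
\[
\mathsf D(\{-\rho,\dots,\rho\}^m)\le\Gamma(m)\,\rho^m(m+1)^{(m+1)/2},\qquad
\mathsf D(\{-1,1\}^m)\le\Gamma(m)\,\frac{(m+1)^{(m+1)/2}}{2^{m-1}} .
\]
Hence both bounds of Theorem~\ref{th:KOW} are tight up to a factor $2^{o(m)}$.
\end{corollary}

\begin{proof}
Let the columns of $A$ be the elements of $V$. The multiplicity vector of a minimal zero-sum sequence belongs to the Graver basis of $A$, and its $l_1$-norm is the length of the sequence. The first bound follows from Corollary~\ref{cor:Graver} and \eqref{eq:norms}.

The set $\{-1,1\}^m$ generates a sublattice of index $2^{m-1}$ in $\ZZ^m$. Writing the columns in a basis of this sublattice preserves $\ker A$ and divides $\RC(A)$ by $2^{m-1}$. This gives the second bound.
\end{proof}

\section*{Appendix}

\begin{proof}[Proof of Lemma~\ref{lm:gauss}]
All three statements use the identity
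\[
\varphi(p+\varepsilon)=\varphi(p)\cdot\exp\Bigl(-\frac{\langle p,\varepsilon\rangle}{m^2}\Bigr)\cdot\exp\Bigl(-\frac{|\varepsilon|^2}{2m^2}\Bigr).
\]

For Statement 1, the last factor is at least $e^{-s^2/2}$. By Jensen's inequality, the middle factor has expectation at least $1$.

For Statement 2, choose a basis of $\LC$ consisting of lattice vectors of length at most $1$. Let $\Pi$ be the half-open parallelepiped with these edges, centered at the origin. Its volume $\delta$ is the index in $\Lambda$ of the sublattice generated by the basis. A uniformly random point of $\Pi$ has mean zero and length at most $m/2$. By Statement 1,
\[
\varphi(p)\le\frac{e^{1/8}}\delta\int_{p+\Pi}\varphi .
\]
When $p$ runs over a translate of $\Lambda$, the sets $p+\Pi$ cover each point of $\LC$ exactly $\delta$ times. Summing over $p$ proves the statement.

For Statement 3, let $v_1,\dots,v_r$ be the edges, where $r\le m$. Put $s_i=\langle p,v_i\rangle/m^2$, so that $s_i^2\le12.25/m$. Write $\varepsilon=\sum_iU_iv_i$, where the $U_i$ are independent and uniform on $[-1/2,1/2]$. We have
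\[
\EE\,e^{-s_iU_i}=\frac{\sinh(s_i/2)}{s_i/2}\le e^{s_i^2/24}.
\]
Therefore $\EE\,\varphi(p+\varepsilon)\le e^{12.25/24}\varphi(p)\le e^{0.52}\varphi(p)$.
\end{proof}

\end{document}
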